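\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\cyl}{g_{\mathrm{cyl}}}

\title{Ricci flow and the space of metrics with positive isotropic curvature on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $n=4$ or $n\geq 12$. We show that the space of metrics with positive isotropic curvature on $\Sp^n$ is weakly homotopy equivalent to its subspace of round metrics, and hence to the group of diffeomorphisms of the $n$-disc fixing the boundary. This is a counterpart of a theorem of Bamler and Kleiner on positive scalar curvature in dimension three. We cut a family of Ricci flows along necks and follow an additive obstruction until the flows are extinct.
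\end{abstract}

\section{Introduction}

Huang [Hu] proved that a complete 4-manifold with uniformly positive isotropic curvature, bounded geometry and no essential incompressible space form is a possibly infinite connected sum of standard manifolds. His method builds on [H], [P], [CZ] and [BBM]. One cuts the evolving, possibly noncompact, manifold along a maximal disjoint family of necks. The highly curved parts are discarded because their topology is known, and what remains disappears in finite time. Here we also cut along necks, for a different problem, that of finding the homotopy type of the space of all such metrics. Write $\cR(M)$ for the space of metrics with positive isotropic curvature on $M$, with the $C^\infty$ topology.

\begin{thm}\label{main}
Let $n=4$ or $n\geq 12$. The inclusion of the space of metrics of constant sectional curvature $1$ on $\Sp^n$ into $\cR(\Sp^n)$ is a weak homotopy equivalence.
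\end{thm}

\noindent (In these dimensions $\Sp^n$ is the only closed simply connected manifold with such a metric.)

\begin{cor}\label{cor}
Let $n=4$ or $n\geq12$.

i. $\cR(\Sp^n)$ is weakly homotopy equivalent to $\Diff_\partial(D^n)$.

ii. For $n\geq 12$ the path components of $\cR(\Sp^n)$ are in bijection with the group $\Theta_{n+1}$ of homotopy $(n+1)$-spheres. For example, $\cR(\Sp^{14})$ has exactly $16256$ components.

iii. $\cR(\Sp^4)$ is not contractible.

iv. A smooth $\Sp^n$-bundle over a CW complex has a fibrewise metric of positive isotropic curvature if and only if its structure group reduces to $O(n+1)$.
\end{cor}

Following [MM], we say that $g$ has positive isotropic curvature (PIC) if
\[
I_g(e):=R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}>0
\]
for every orthonormal 4-frame $e=(e_1,\dots,e_4)$. This implies that the scalar curvature $R$ is positive. We abbreviate ``locally conformally flat'' to LCF.

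Ricci flow with surgery for PIC metrics is due to Hamilton [H] and Chen--Zhu [CZ] for $n=4$, and to Brendle [B] for $n\geq 12$. Brendle--Tsiamis [BT] have recently completed the classification of closed PIC manifolds in all dimensions. Much less is known about the space of metrics. Chen and X.-T. Huang [CH], adapting work of Marques [Ma] in dimension three, proved path-connectedness of the quotient $\cR(M)/\Diff(M)$ for $\Sp^4$ and some other 4-manifolds. As far as we know, no homotopy group of $\cR(\Sp^n)$ itself had been identified for any $n\geq4$. Under stronger con\-di\-tions the Ricci flow develops no necks and retracts the space of metrics onto the round ones [BS]. This gives part iv for quarter-pinched metrics; see [FGKO]. In dimension three, Bamler and Kleiner [BK2] overcame the necks and proved that the space of metrics of positive scalar curvature is empty or contractible.

From [BK2] we take two ideas: to use a continuous family of singular Ricci flows, and to deform towards LCF metrics. Bamler and Kleiner build the deformation by induction backwards in time. We argue differently. Suppose that the pair formed by the PIC metrics and the LCF ones is $(k-1)$-connected. Then the obstruction to deforming a $k$-parameter family into LCF metrics is \emph{additive} when the manifold is cut along necks. We cut the time slices, which may be noncompact, along necks (compare [Hu]). The highly curved pieces contribute nothing. So the sum over all pieces is conserved by the flow, and it vanishes because the flow becomes extinct.

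The dimension restriction enters only through fact (S) in Section 2 and Theorem \ref{flow}, both of which are quoted. We expect the estimates of [BT] to supply Theorem \ref{flow} for $5\leq n\leq 11$, and our proof would then apply unchanged, but we do not claim this here.

Section 2 defines the obstruction and proves its additivity. In Section 3 we cut a family of flows into pieces and deduce Theorem \ref{main}. Appendix A treats conformal necks, and Appendix B contains two lemmas on continuous dependence.

\section{Pieces and an additive obstruction}

From now on $n=4$ or $n\geq12$. We use two known facts.

\medskip
(S) A closed simply connected PIC manifold is diffeomorphic to $\Sp^n$ ([H], [CZ], [B]).

(K) An LCF conformal class on a closed simply connected manifold is the pullback of the round class by a diffeomorphism, the developing map, which is unique up to a M\"obius transformation [K]. This map is obtained by parallel transport in the flat Cartan connection. So, once normalized at a point, it depends continuously on the class.
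\medskip

For a function $\psi>0$, the metric $\psi^{-2}g$ has PIC if and only if
\begin{equation}\label{conf}
\psi\, I_g(e)+2\sum_{i=1}^4\nabla^2\psi(e_i,e_i)-4\frac{|\nabla\psi|^2}{\psi}>0
\end{equation}
for all $g$-orthonormal 4-frames. The left side is concave in $\psi$, so the solutions form a convex set. Let $\cyl=g_{\Sp^{n-1}}+dz^2$. For $g=\cyl$ and $\psi=w(z)$, put $p=w'/w$ and $a=\sum_i dz(e_i)^2\in[0,1]$. Then \eqref{conf} reads
\begin{equation}\label{cylconf}
(4-2a)(1-p^2)+2ap'>0 .
\end{equation}

\noindent\textbf{Definition.} A \emph{piece} is a compact connected oriented $n$-manifold $P$, possibly without boundary, with the following data. Each boundary component has a collar parametrized by $\Sp^{n-1}\times(-1,0]$ and a radius $\rho>0$. We require that the closed manifold $\hat P$, obtained by attaching a disc along each parametrization, be diffeomorphic to $\Sp^n$. Let $\cP(P)$ be the space of PIC metrics on $P$ that agree with $\rho^2\cyl$ to infinite order along each boundary component. Let $\cL(P)$ be its subspace of LCF metrics.
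\medskip

The attached discs are called \emph{caps}. On a cap and its collar we use the coordinate $x=e^{-z}\theta\in\mathbb R^n$, where $\theta\in\Sp^{n-1}$, so that the cap is $\{|x|\leq1\}$. Fix a function $w(z)$ which equals $1$ near $z\leq0$, has $w'/w$ nondecreasing, and is a multiple of $\cosh(z-z_0)$ for large $z$. By \eqref{cylconf}, the metric $\rho^2w^{-2}\cyl$ extends each $h\in\cP(P)$ to a smooth metric $\hat h\in\cR(\hat P)$. By (S), a compact connected simply connected oriented manifold with collared spherical boundary is a piece as soon as it carries a PIC metric with the above boundary behaviour.

Write $\cR=\cR(\Sp^n)$ and $\cL=\cL(\Sp^n)$.

\begin{lem}\label{convex}
i. The map sending a metric to its conformal class is a homotopy equivalence from $\cP(P)$ onto its image, and likewise for $\cL(P)$.

ii. The inclusion of the metrics of constant curvature $1$ into $\cL$ is a weak homotopy equivalence.
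\end{lem}

\begin{proof}
In i, local sections are obtained by keeping the volume form fixed. The fibres are convex in $\psi$ by \eqref{conf}. So a partition of unity gives a global section, and linear interpolation of $\psi$ deforms the space onto it. By i and (K), the inclusion in ii is equivalent to the projection $\Diff(\Sp^n)/O(n+1)\to\Diff(\Sp^n)/\text{M\"ob}(\Sp^n)$, whose fibre is hyperbolic space.
\end{proof}

The next proposition is an analogue of Chernysh's theorem [C] for positive scalar curvature. It is proved in Appendix A.

\begin{prop}\label{cap}
The maps $\cP(P)\to\cR(\hat P)$ and $\cL(P)\to\cL(\hat P)$ given by $h\mapsto\hat h$ are weak homotopy equivalences.
\end{prop}

Let $\cX$ and $\cX_0$ be the homotopy quotients of $\cR$ and $\cL$ by the group $\Diff^+(\Sp^n)$ of orientation preserving diffeomorphisms. By Lemma \ref{convex}, $\cX_0\simeq BSO(n+1)$, which is simply connected. The pairs $(\cR,\cL)$ and $(\cX,\cX_0)$ have the same relative homotopy sets. Fix $k\geq0$ and put
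\[
G=H_k(\cX,\cX_0;\mathbb Z)\ \ \text{if }k\geq1,\qquad G=\pi_0(\cX)\ \ \text{if }k=0 .
\]
When $k=0$, we denote by $0$ the component containing $\cX_0$.

A \emph{$k$-family} on a piece $P$ is a map $h:(D^k,\partial D^k)\to(\cP(P),\cL(P))$; for $k=0$ it is a single metric. After an oriented identification $\hat P\cong\Sp^n$, the capped family $\hat h$ defines an element
\[
o(h)\in G .
\]
This element is unchanged by homotopies of maps of pairs, and by pullback under continuous families of orientation preserving diffeomorphisms. By convexity it depends only on the conformal classes of $\hat h$. It vanishes if $h$ takes all its values in $\cL(P)$.

\begin{lem}\label{add}
For $k=0$, connected sum makes $G$ a commutative monoid with neutral element $0$. For every $k\geq 0$ the following hold.

i. Suppose that a piece is the union of pieces $P_1,\dots,P_l$, glued along collared boundary spheres of matching radii. If $h_i$ is a $k$-family on $P_i$, then
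\[
o(h_1\cup\dots\cup h_l)=o(h_1)+\dots+o(h_l).
\]

ii. Suppose that $k=0$, or that $(\cR,\cL)$ is $(k-1)$-connected. Then a $k$-family $h$ on $\Sp^n$ with $o(h)=0$ is homotopic, relative to $\partial D^k$, to a family in $\cL$.
\end{lem}

\begin{proof}
Every gluing sphere separates. By induction on $l$, and by first capping the boundary spheres that are not glued, we reduce i to the case of two pieces $P_1,P_2$ with one boundary sphere each.

Suppose that the metric $h_2$ is LCF. By (K) there is a unique conformal diffeomorphism $\hat P_2\to\mathbb R^n\cup\{\infty\}$ that is the inversion $x\mapsto x/|x|^2$ on the cap of $P_2$. It maps $P_2$ onto the unit disc, which we identify with the cap of $P_1$. Together with the identity of $P_1$, it gives an orientation preserving conformal diffeomorphism
\begin{equation}\label{absorb}
(P_1\cup P_2,\,h_1\cup h_2)\longrightarrow(\hat P_1,\,\hat h_1).
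\end{equation}
This map depends continuously on $h_2$.

Let $k\geq1$, and divide $D^k$ into half-discs $D_+$ and $D_-$. There is a self-map of the pair $(D^k,\partial D^k)$, homotopic to the identity, that sends $D_-$ into $\partial D^k$. So we may assume that $h_1$ is LCF over $D_-$, and similarly that $h_2$ is LCF over $D_+$. Then $o(h_1\cup h_2)$ is the sum of the classes of its restrictions to $D_+$ and $D_-$. By \eqref{absorb} these classes are $o(h_1)$ and $o(h_2)$.

Let $k=0$. By Proposition \ref{cap}, any two elements of $G$ are represented by metrics on pieces with one boundary sphere of radius $1$. Define their sum by gluing these metrics. Suppose that $h\in\cP(P)$ and $h'\in\cP(P')$ represent the same element. Then $\hat h$ is joined in $\cR(\hat P)$ to $\varphi^*\hat h'$, for some orientation preserving diffeomorphism $\varphi$. Choose the cap coordinates to be positively oriented. By the disc theorem we may take $\varphi$ to be the identity in these coordinates near the cap. Proposition \ref{cap} then joins $h$ to $\varphi^*h'$ in $\cP(P)$. Since $SO(n)$ is connected, the gluing isometry does not matter either. So the sum is well defined and commutative, and i holds. Associativity follows by gluing a chain of three pieces in two orders, and \eqref{absorb} shows that $0$ is neutral.

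Part ii is clear for $k=0$. For $k\geq2$ it is the relative Hurewicz theorem, since $\cX_0$ is simply connected. For $k=1$, the space $\cX$ is connected, $\pi_1(\cX,\cX_0)$ is identified with $\pi_1(\cX)$, and $G$ is the abelianization of this group. Any two of its elements are represented by 1-families $h_1,h_2$ on pieces with one boundary sphere. The argument above shows that $h_1\cup h_2$ represents their product. Exchanging $D_+$ and $D_-$ shows that it also represents their product in the other order. Thus $\pi_1(\cX)$ is abelian, and ii follows.
\end{proof}

\section{Cutting a family of Ricci flows}

A Ricci flow spacetime is an $(n+1)$-manifold with a time function $t$, a vector field $\partial_t$ with $\partial_tt=1$, and metrics on the time slices that satisfy the Ricci flow equation along $\partial_t$. The next theorem collects the known properties of the singular Ricci flow that we need.

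\begin{thm}\label{flow}
To each $g\in\cR$ is associated a connected oriented Ricci flow spacetime $\cM(g)$, with initial slice $(\Sp^n,g)$, such that:

(a) All time slices have PIC, and they are empty for $t\geq n/(2\min R_g)$. The sets $\{R\leq K\}$ are compact. If $g$ is round, $\cM(g)$ is the shrinking round sphere.

(b) Every compact connected $n$-dimensional submanifold of a time slice embeds in $\Sp^n$.

(c) Let $g_j\to g$, and let $x_j\in\cM(g_j)$ with $R(x_j)\to\infty$. The time slices, pointed at $x_j$ and rescaled by $R(x_j)$, subconverge smoothly to a slice of a round sphere, a round cylinder, the Bryant soliton, or Perelman's ancient solution on $\Sp^n$.

(d) Let $g_j\to g$. There are time-preserving embeddings $\Phi_j$ into $\cM(g_j)$, defined on open sets that exhaust $\cM(g)$ and equal to the identity on the initial slice, under which the metrics and the time vector fields converge smoothly on compact sets. For each $K$ there is a compact subset of $\cM(g)$ whose image contains $\{R\leq K\}$ for all large $j$.
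\end{thm}

The spacetime $\cM(g)$ is the limit, in the sense of Kleiner--Lott [KL], of the flows with surgery of [CZ] and [B]; see [Ha] and [L, Section 6]. Those flows consist of spheres and have no quotient necks. This gives (a) and (b), and it excludes quotients in (c). Part (c) combines the canonical neighborhood property with the classification of $\kappa$-solutions in [BN] and [BDNS]. Part (d) is the stability theorem of Bamler--Kleiner [BK1], in Haslhofer's higher-dimensional version [Ha].

We call the limits in (c) \emph{models}. They have PIC and are rotationally symmetric, hence LCF. The noncompact ones are asymptotic to the round cylinder at the scale of the curvature.

Let $I=[0,1]$, and let $g_s\in\cR$ ($s\in I^k$) be a continuous family with $g_s$ of constant curvature $1$ for $s\in\partial I^k$. Choose $T$ strictly larger than all the bounds in (a), and put $Y=I^k\times[0,T]$. For $y=(s,t)\in Y$, let $(N_y,g_y)$ be the time-$t$ slice of $\cM(g_s)$. The following lemma is analogous to results in [BK2, Section 4], and is proved in Appendix B.

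\begin{lem}\label{family}
The union $\cN$ of the $N_y$ has a topology in which each set $\{R\leq K\}$ is compact, and for which the following holds. Every compact subset of $N_y$ lies in a product neighborhood $O\times\Omega\subset\cN$, where $O$ is a neighborhood of $y$ and $\Omega\subset N_y$ is open. The metrics, the orientations and the transition maps between product neighborhoods depend continuously on the parameter in $C^\infty_{\mathrm{loc}}$.
\end{lem}

We subdivide $Y$ by a grid into closed cubes $q$ of dimension $k+1$. The cubes and their faces of all dimensions are called \emph{cells}. A cell is a \emph{bottom}, \emph{top} or \emph{side} cell if it lies in $I^k\times\{0\}$, $I^k\times\{T\}$ or $\partial I^k\times[0,T]$ respectively. A \emph{piece over a cell} $e$ is a bundle of pieces $P_y\subset N_y$ ($y\in e$), with continuously varying collars and constant radii. Since $e$ is contractible, such a bundle has a trivialization that respects the collars.

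\begin{prop}\label{cut}
There are a grid, a continuous family $\tilde g_y$ of PIC metrics on $N_y$, and for each cell $e$ finitely many pieces over $e$ with disjoint interiors and with $\tilde g_y\in\cP(P_y)$. Some of these pieces are called thin, and the following hold.

i. Let $f$ be a face of $e$. Each piece $P$ over $e$ restricts over $f$ to a union of pieces over $f$, glued along their collars. If $P$ is thin, so are all of these. Every remaining piece over $f$ is thin.

ii. Over a bottom cell the only piece is $\Sp^n$, and $\tilde g_y=g_s$. Over a top cell there is no piece. Over a side cell there is at most one piece, and it is a round sphere.

iii. Each thin piece over a cell of dimension at most $k$ carries a continuous family $g'_y\in\cL(P_y)$ such that the segment from $\tilde g_y$ to $g'_y$ lies in $\cP(P_y)$. These families are compatible with restriction to faces, and $g'_y=\tilde g_y$ over side cells.
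\end{prop}

\begin{proof}
Put $\varrho=\sqrt{(n-1)(n-2)/R}$, $m=3^{k+1}$ and $L=100m$. Fix $\delta\ll L^{-1}$, depending only on $n$ and $k$. Call $x\in N_y$ a \emph{neck point} if $(N_y,\varrho(x)^{-2}g_y,x)$ is $\delta$-close in $C^{[1/\delta]}$ to the cylinder $\Sp^{n-1}\times(-\delta^{-1},\delta^{-1})$. We shall take a curvature threshold $\Lambda$ to be large, and then take the grid very fine depending on $\Lambda$. We write $o(1)$ for quantities that tend to zero uniformly, at the scale of the curvature, as $\Lambda\to\infty$.

\medskip
\emph{Step 1. Collars.} Consider a point in the middle half of a $\delta$-neck centered at a point with $R\geq\Lambda/2$. By Theorem \ref{flow}(c), the slice is $o(1)$-close there to a rotationally symmetric model. Near the point the model has the form $\rho^2e^{2u(z)}\cyl$, with $u$ small in $C^2$ because $\delta$ is small. These coordinates give an embedding $\kappa:\Sp^{n-1}\times[-2,2]\to N_y$, centered at the point, with two properties:
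\begin{itemize}
\item $\rho^{-2}\kappa^*g_y$ is as $C^2$-close to $\cyl$ as we wish, if $\delta$ is small;
\item along any sequence with $\Lambda\to\infty$, the rescaled maps $\kappa$ subconverge smoothly to a \emph{conformal} embedding into a model.
\end{itemize}
We call $\kappa$ a \emph{collar} and its central sphere a \emph{cut}. A cut lying well inside a $\delta$-neck is isotopic there to a cross-section; see [H] or [Hu, Appendix A]. We shall use systems of cuts in $N_y$ such that
\begin{equation}\label{dense}
\text{each neck point $x$ with $R(x)\geq\Lambda/2$ is within $3L\varrho(x)$ of a cut.}
\end{equation}

\noindent\textbf{Claim 1.} There is a constant $A\geq1$ with the following property for all large $\Lambda$. Assume \eqref{dense}. Then a path in $N_y\cap\{R\geq\Lambda/2\}$ that starts at $x$ and meets no cut stays in $B(x,A\varrho(x))$, and $R\leq AR(x)$ along it.
\medskip

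Proof of Claim 1. Suppose that the distance bound fails along a sequence with $A,\Lambda\to\infty$. Rescale at $x$ and pass to a model, which must be noncompact. The paths run out along one of its ends. So at bounded distance from $x$ they cross a $\delta$-neck from one end to the other, and we may center this neck on the path. By \eqref{dense} the neck contains a cut separating its ends, which is a contradiction. After $A$ is enlarged, the curvature bound follows from the distance bound and Theorem \ref{flow}(c).

\medskip
\emph{Step 2. A system of cuts for each cube.} By Lemma \ref{family}, finitely many open sets $O$ cover $Y$, each with a product neighborhood $O\times\Omega$ that contains all points over $O$ with $R\leq10A\Lambda$. Let $q^*$ be the union of $q$ and the cubes that meet it. Take the grid so fine that each $q^*$ lies in one such $O$, which we assign to $q$. We also require the metrics and the transition maps to vary only by $o(1)$ over $q^*$.

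We treat the cubes one after another. Pick $y_q\in q$. In $N_{y_q}$ choose a maximal set of neck points $x$ with $R(x)\geq\Lambda/2$ such that the balls $B(x,L\varrho(x))$ are disjoint. This set is locally finite. For each such $x$ place one collar, centered at axial distance at most $L\varrho(x)/4$ from $x$. We ask that it be at distance at least $\varrho(x)$ from all collars already assigned to cubes that meet $q$. This is possible for the following reason. There are fewer than $m$ such cubes. The cuts of each are more than $L\varrho$ apart, so each cube excludes a length of at most $20\varrho$ from a window of length $50m\varrho$. By maximality, \eqref{dense} holds.

Let $W_q$ be the union of the closures of those components of the complement of the cuts that meet $\{R\leq2\Lambda\}$. By Claim 1, $R\leq2A\Lambda$ on $W_q$. Hence $W_q$ is compact, and its boundary consists of cuts. We assign to $q$ the finitely many cuts contained in $W_q$, with their collars. Using the product neighborhood assigned to $q$, we transport these and $W_q$ to all $N_y$ with $y\in q^*$. Since the grid is fine, $W_q$ contains $N_y\cap\{R\leq\Lambda\}$. Also, collars of two cubes $q,q'$ that meet stay at least $\varrho/2$ apart over $q^*\cap q'^*$.

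Choose continuous functions $\theta_q:Y\to[0,1]$ with $\theta_q=1$ on $q$ and support in $q^*$, such that the supports of $\theta_q$ and $\theta_{q'}$ meet only if $q$ and $q'$ do. Let $\chi(z)$ be a bump function with support in $(-2,2)$ and equal to $1$ on $[-1,1]$. Put
\[
\tilde g_y=g_y+\sum_q\theta_q(y)\sum_{\kappa\text{ assigned to }q}\chi\cdot\big(\kappa_*(\rho^2\cyl)-g_y\big).
\]
At each point at most one term of the sum is nonzero. On collars, $\tilde g_y$ is $C^2$-close to a cylinder, so it has PIC with a uniform margin. For $y\in q$ it is exactly cylindrical on the middle half of each collar assigned to $q$.

For a cell $e$, let $W_e=\bigcup_{q\supset e}W_q$. The pieces over $e$ are the closures of the components left when all cuts assigned to cubes $q\supset e$ are removed from $W_e$. By Theorem \ref{flow}(b) every cut separates, and these closures are simply connected. So they are indeed pieces. A piece over $e$ is \emph{thin} if the scalar curvature of $g_y$ exceeds $\Lambda$ on it for all $y\in e$.

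If $f$ is a face of $e$, every cube containing $e$ contains $f$. Moreover $W_e$ contains $\{R\leq\Lambda\}$. This proves i. For large $\Lambda$ and a fine grid, the cubes near the bottom have $W_q=\Sp^n$ and no cuts, and those near the top have $W_q=\emptyset$. Near the side, the set $\{R\leq10A\Lambda\}$ lies in a nearly round closed component, which has no neck points. This proves ii.

\medskip
\emph{Step 3. Thin pieces.}

\medskip
\noindent\textbf{Claim 2.} Take a sequence $\Lambda_j\to\infty$ and thin pieces $P^j$ over cells $e_j$. After rescaling and passing to a subsequence, there are a piece $Q$ and trivializations $P^j_y\cong Q$, respecting the collars near the boundary, with the following properties. The conformal classes $[\tilde g_y]$ converge smoothly, uniformly in $y\in e_j$, to one LCF class $c_0$. The metrics $\tilde g_y$ are $o(1)$-close to a compact set of PIC metrics.
\medskip

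Proof of Claim 2. The piece $P^j$ lies in $W_q$ for some $q\supset e_j$, and its interior misses the cuts of $q$. Over $y_q$ it lies in $\{R\geq\Lambda_j/2\}$. By Claim 1 its rescaled diameter is bounded, so it meets a bounded number of collars. Pass to a model. The collars converge to conformal embeddings, and those at the boundary are disjoint. So the pieces converge to a compact domain $Q$ in the model. They vary only by $o(1)$ over $e_j$, and an isotopy of size $o(1)$ makes the identifications match the boundary collars exactly. In the limit, the change from $g_y$ to $\tilde g_y$ is conformal, whatever the values of the $\theta_{q'}(y)$ are. These values range over a compact set, and the limit metrics have PIC. The claim follows.

\medskip
We now construct, by induction on $\dim e\leq k$, LCF classes $c'_y$ on the thin pieces. They will agree with $[\cyl]$ to infinite order along the boundary. We then let $g'_y$ be the metric in $c'_y$ with the same volume form as $\tilde g_y$, so that $g'_y$ has the required boundary behaviour. We shall arrange that
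\[
\|g'_y-\tilde g_y\|:=\sum_{l\geq0}2^{-l}\min\big\{1,\ \sup\varrho^{\,l}|\nabla^l(g'_y-\tilde g_y)|\big\}=o(1).
\]
Over side cells put $c'_y=[\tilde g_y]$. Let $P$ be a thin piece over another cell $e$. By i and the inductive hypothesis, the classes already chosen glue to a family of LCF classes on $P$ over $\partial e$, with error $o(1)$. Consider any sequence of such pieces, and a subsequence as in Claim 2. The families over $\partial e_j$ converge uniformly to $c_0$. By Lemma \ref{loc} they extend over $e_j$ to families that also converge uniformly to $c_0$. (If $e_j$ is a point, take $c_0$ itself.) Thus extensions exist for large $\Lambda$, and the infimum of their errors tends to zero uniformly. Choose one whose error is within $\Lambda^{-1}$ of the infimum. This completes the induction.

By the last assertion of Claim 2, the segments from $\tilde g_y$ to $g'_y$ have PIC once $\Lambda$ is large. This proves iii.
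\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{convex}, it suffices to show by induction on $k\geq0$ that $(\cR,\cL)$ is $k$-connected. If $k\geq1$, assume that it is $(k-1)$-connected. By Proposition \ref{cap}, so is $(\cP(P),\cL(P))$ for every piece $P$.

Let $g=(g_s)_{s\in I^k}$ be a $k$-family on $\Sp^n$. By Lemma \ref{convex} we may assume that $g_s$ has constant curvature $1$ for $s\in\partial I^k$. By Lemma \ref{add} we only have to show that $o(g)=0$. Apply Proposition \ref{cut}.

A \emph{flattening} of a piece $P$ over $e$ is a continuous family $H_{y,\tau}\in\cP(P_y)$, for $(y,\tau)\in e\times I$, with $H_{y,0}=\tilde g_y$ and $H_{y,1}\in\cL(P_y)$. Over cells of dimension at most $k$, give the thin pieces the linear flattenings of Proposition \ref{cut} iii. Give all pieces over side cells the constant flattening. We flatten the remaining pieces over cells $e$ with $\dim e\leq k-1$ by induction on $\dim e$. The flattenings over the proper faces of $e$ glue to a flattening of $P$ over $\partial e$. Together with $\tilde g$, this gives a map of the disc
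\begin{equation}\label{disc}
(e\times\{0\})\cup(\partial e\times I)
\end{equation}
into $\cP(P)$ that sends its boundary into $\cL(P)$. Since $(\cP(P),\cL(P))$ is $(k-1)$-connected, the map extends to a flattening over $e$.

Now let $f$ be an oriented $k$-cell and $P$ a piece over $f$, or a union of such pieces forming a piece. The same construction \eqref{disc} gives a $k$-family on $P$. Denote its class by $o(P,f)\in G$. It vanishes whenever the flattening extends over $f$. In particular it vanishes if $P$ is thin or if $f$ is a side cell. Put
\[
c(f)=\sum_{P\text{ a piece over }f}o(P,f).
\]
Let $q$ be a cube and $f$ a $k$-dimensional face of $q$. By Lemma \ref{add} i and Proposition \ref{cut} i,
\begin{equation}\label{sum}
c(f)=\sum_{P\text{ a piece over }q}o(P,f),
\end{equation}
because the pieces over $f$ that are left out are thin.

Suppose that $k\geq1$, and fix a piece $P$ over $q$. Add the chains \eqref{disc} for all faces $f$ of $q$, with the boundary orientation. The parts $\partial f\times I$ cancel in pairs. What remains is the boundary of the chain $\tilde g|_q$ in $\cP(P)$. Hence $\sum_{f\subset\partial q}o(P,f)=0$, and by \eqref{sum} $c$ is a cocycle on $Y$. Its sum over $\partial Y$ is therefore zero. It vanishes on top and side cells, so its sum over the bottom cells is zero. In that sum the parts $\partial f\times I$ again cancel in pairs, except over $\partial I^k$, where they lie in $\cL$. So the sum equals $o(g)$, and $o(g)=0$.

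If $k=0$, each cube is an interval, and $o(P,f)$ is the same at its two endpoints. By \eqref{sum}, $c$ takes the same value at all vertices of $[0,T]$. This value is $o(g)$ at $0$, and it is $0$ at $T$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The space of metrics of constant curvature $1$ is $\Diff(\Sp^n)/O(n+1)\simeq\Diff_\partial(D^n)$, which gives i. For $n\geq5$ one has $\pi_0\Diff_\partial(D^n)\cong\Theta_{n+1}$ by [Ce], and $|\Theta_{15}|=16256$ by [KM]. This gives ii. Part iii follows from Watanabe's theorem [W] that $\Diff_\partial(D^4)$ is not contractible. For iv, a fibrewise PIC metric is a section of the associated bundle with fibre $\cR$. By Theorem \ref{main} it is homotopic to a fibrewise round metric, which is a reduction to $O(n+1)$. The converse is clear.
\end{proof}

\appendix
\section{Conformal necks}

We prove Proposition \ref{cap}. The conformal change used below goes back to Micallef and Wang [MW].

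Let $\cC$ be the space of conformal classes on $\hat P$ that contain a PIC metric. For $0<\lambda\leq1$, let $P_\lambda$ be the piece obtained from $\hat P$ by removing the discs $\{|x|<\lambda\}$, with the same radii as $P$. Let $\cC_\lambda\subset\cC$ consist of the classes that are Euclidean on these discs and contain, on $P_\lambda$, a metric of $\cP(P_\lambda)$. Prolonging the cylinders shows that $\cC_\lambda$ increases as $\lambda$ decreases. By Lemma \ref{convex}, we must show that $\cC_1\subset\cC$ is a weak equivalence, and the same for the subspaces of LCF classes.

Choose an isotopy $d_\tau$ of $\hat P$, with $d_0=\mathrm{id}$, such that $d_\tau(x)=\lambda^\tau x$ near each cap. Then $d_\tau^*$ preserves $\cC_1$ and $\cC_\lambda$, and $d_1^*\cC_\lambda=\cC_1$. So $\cC_1\subset\cC_\lambda$ is a homotopy equivalence, also for LCF classes. It therefore suffices to deform a given map $(D^j,\partial D^j)\to(\cC,\cC_1)$, relative to $\partial D^j$, into some $\cC_\lambda$, and to do this through LCF classes if the given classes are LCF. Represent the classes by a continuous family of PIC metrics $g$. We work in one cap at a time, and put $r=|x|$. All constants are uniform over the family.

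First we arrange that $g(0)=\mu^2|dx|^2$ for some $\mu>0$. Let $S$ be $-\frac12$ times the logarithm of the matrix of $g(0)$, normalized to determinant one. Pull back by the flow of a cutoff of the vector field $Sx$. Over $\partial D^j$ we have $S=0$, so nothing changes there.

Let $\psi=\psi(r)$ satisfy $r\psi'/\psi=\alpha(r)$, with $0\leq\alpha\leq1$ and $\alpha'\leq0$. For the Euclidean metric, the last two terms of \eqref{conf}, divided by $\psi$, add up to
\[
r^{-2}\big[(4-2a)\,\alpha(2-\alpha)+2ar\alpha'\big]\ \geq\ 2r^{-2}(\alpha+r\alpha'),
\]
where $a=\sum_i dr(e_i)^2$. For $g=\mu^2|dx|^2+O(r)$ there is a factor $\mu^{-2}$ and an error of size at most $C(\alpha+r|\alpha'|)/r$. So there is $r_0>0$ such that \eqref{conf} holds wherever $0<r\leq r_0$ and $r\alpha'\geq-\alpha/2$. Take $\alpha=0$ for $r\geq r_0$. On $[r_0/2,r_0]$ take $\alpha$ so small in $C^1$ that the term $I_g$ dominates, with $\alpha(r_0/2)>0$. For smaller $r$ let $\alpha$ increase to $1$, subject to $r\alpha'\geq-\alpha/2$. Then $\psi^{-2}g$ has PIC off the center, is a constant multiple of $g$ for $r\geq r_0$, and is a constant multiple of $r^{-2}g$ near the center.

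Let $\chi$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For small $\lambda_0$ and $\tau\in I$ put
\[
g_\tau=g+\tau\chi(r/\lambda_0)\big(\mu^2|dx|^2-g\big).
\]
On $\{r\leq2\lambda_0\}$ the metric $\psi^{-2}g_\tau$ is $O(\lambda_0)$-close in $C^2$ to a round cylinder, so it has PIC. Close it up inside $\{r<\lambda_0\}$ by a translate of the conformal factor $w^{-2}$ of Section 2. After dilation by $\lambda_0^{-1}$, the result converges smoothly to the capped cylinder as $\lambda_0\to0$. So $[g_\tau]\in\cC$ for small $\lambda_0$.

The metric $\psi^{-2}g_1$ is an exact cylinder on $\{0<r\leq\lambda_0\}$. By \eqref{cylconf}, we can change its radius slowly and conformally to the prescribed value $\rho$. Hence $[g_1]\in\cC_\lambda$ for some uniform $\lambda>0$. If $[g]$ is Euclidean on $\{r\leq2\lambda_0\}$, then $[g_\tau]=[g]$ for all $\tau$. In particular the homotopy of classes is constant over $\partial D^j$. This proves the first assertion.

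Now suppose that all the classes are LCF. By (K), each has a unique conformal chart $F$ near $0$ such that $F(0)=0$, $dF(0)=\mathrm{id}$ and $\det dF$ is critical at $0$. It depends continuously on the class, and it is the identity over $\partial D^j$. For small $\lambda_1$ the maps
\[
x\mapsto x+\tau\chi(r/\lambda_1)\big(F^{-1}(x)-x\big),\qquad\tau\in I,
\]
are $C^1$-close to the identity, so they are diffeomorphisms. Pulling back by them deforms the family, through LCF classes and relative to $\partial D^j$, to classes that are Euclidean near $0$. The previous construction, with $2\lambda_0<\lambda_1$, does not change such classes and shows that they lie in some $\cC_\lambda$. \qed

\section{Two lemmas on continuous dependence}

\begin{proof}[Proof of Lemma \ref{family}]
Let $y_0=(s_0,t_0)$ and $x_0\in N_{y_0}$. Since $\cM(g_{s_0})$ is connected, $x_0$ can be reached from the initial slice by finitely many segments, each an integral curve of $\pm\partial_t$ or a geodesic in a time slice. Carry a frame along this path, by the flow of $\partial_t$ and by parallel transport respectively. Record the initial frame, the durations of the integral curves, and the components in the frame of the initial velocities of the geodesics.

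For $y=(s,t)$ near $y_0$, follow the same instructions in $\cM(g_s)$, continue along $\pm\partial_t$ to time $t$, and apply the exponential map in the carried frame. This gives a map $c_y$ from a small ball in $\mathbb R^n$ to $N_y$. By Theorem \ref{flow}(d) and continuous dependence for ordinary differential equations, $\Phi_j^{-1}\circ c_{y_j}\to c_y$ smoothly whenever $y_j\to y$. Hence $c_y$ is defined and is an embedding for $y$ near $y_0$. The same convergence shows that the maps $(y,v)\mapsto c_y(v)$ form an atlas for a Hausdorff topology on $\cN$, in which the transition maps, metrics and orientations are continuous in $y$. The last sentence of Theorem \ref{flow}(d) shows that $\{R\leq K\}$ is compact.

Finally, cover a compact subset of $N_y$ by finitely many charts. Cutoffs and coordinate functions embed a neighborhood of it, fibre by fibre, in a Euclidean space. Nearby fibres have $C^\infty$-close images, and nearest point projection gives the product neighborhood.
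\end{proof}

\begin{lem}\label{loc}
Let $Q$ be a piece. Let $\mathcal F$ be the space of LCF classes on $Q$ that agree with $[\cyl]$ to infinite order along the boundary. Every neighborhood $\mathcal U$ of a point $c_0\in\mathcal F$ contains a neighborhood of $c_0$ that is contractible in $\mathcal U$.
\end{lem}

\begin{proof}
Extend the classes to $\hat Q$ by the Euclidean class on the caps, and identify $(\hat Q,c_0)$ with the round sphere. By (K), each $c$ near $c_0$ is $F_c^*c_0$, where $F_c$ depends continuously on $c$ and $F_{c_0}=\mathrm{id}$. On the $i$-th cap, $F_c$ is conformal. So it agrees there with the time-one map of a small conformal vector field $\xi_i$.

Choose cutoffs $\chi_i$ with disjoint supports, with $\chi_i=1$ near the $i$-th cap, and let $E_\tau$ be the flow of $\sum_i\chi_i\xi_i$. Then $E_1^{-1}\circ F_c$ is close to the identity and fixes the caps pointwise. It therefore equals $\exp X$ for a small vector field $X$ that vanishes on the caps, where $\exp$ is the Riemannian exponential map. The diffeomorphisms $E_\tau\circ\exp(\tau X)$, $\tau\in I$, are close to the identity and conformal on the caps. Pulling back $c_0$ by them gives the required contraction.
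\end{proof}

\end{document}
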